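\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=28truemm,bottom=30truemm,left=29truemm,right=29truemm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\cF{\mathcal F}
\def\cL{\mathcal L}
\def\eps{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Real}{Re}

\title[A nonlinear Stokes paradox]{A nonlinear Stokes paradox for the stationary Navier-Stokes flow in $\R^2$ around a radial flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stationary Navier-Stokes equations in $\R^2$ near a radial flow equal to $\mu x^\perp/|x|^2$ at large distances, where $|\mu|>4\sqrt3$. We show that the velocity at infinity of every nearby solution with finite Dirichlet integral is tied to the net force by the Kutta-Joukowski relation. In particular, if the net force is nonzero, however small, then no solution in a fixed neighborhood of the radial flow vanishes at infinity. No symmetry, decay rate or energy inequality is assumed. We also show that the radial force itself has uncountably many non-radial solutions vanishing at infinity.
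\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the stationary Navier-Stokes system
\begin{equation}\label{NS}
\left\{
\begin{array}{ll}
-\Delta u+u\cdot\nabla u+\nabla p=F, & x\in\R^2,\\
\nabla\cdot u=0, & x\in\R^2,
\end{array}
\right.
\end{equation}
for a velocity $u$ and a pressure $p$. The force $F$ is smooth and compactly supported. A smooth solution with $\nabla u\in L^2(\R^2)$ is called a $D$-solution. The main question about \eqref{NS} is whether the limit $u_\infty$ of $u$ at infinity can be prescribed, and above all whether it can be taken to be zero.

In three dimensions this is possible by the work of Leray \cite{Le}. In the plane, the linear Stokes system has a bounded solution only if the net force $\cF=\int_{\R^2}F\,dx$ vanishes. This is the Stokes paradox. The advection term is expected to remove the obstruction, as it does in the theorem of Finn-Smith \cite{FS} for small $u_\infty\ne0$.

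In exterior domains, the study of general $D$-solutions goes back to Gilbarg-Weinberger \cite{GiW} and Amick \cite{Am}. Korobkov-Pileckas-Russo \cite{KPR} proved that the limit $u_\infty$ always exists. If $u_\infty\neq0$, the far field is described by Smith \cite{Sm} and Sazonov \cite{Sa}. If $u_\infty=0$, neither a decay rate of $u$ nor the energy equality is known in general. Outside a disk, Hillairet-Wittwer \cite{HW} constructed decaying solutions near $\mu x^\perp/|x|^2$ for $|\mu|>4\sqrt3$, using the fact that rotation improves the decay of the vorticity. See \cite{GHM,Hi} for further results of this type. In those problems the net force is not part of the data.

In $\R^2$ the net force is prescribed. Decaying solutions were constructed by Yamazaki \cite{Ya} for small symmetric forces, and by Maekawa-Tsurumi \cite{MT} near small radial flows without symmetry. In both works $\cF=0$. For $\cF=0$, Guillod-Wittwer \cite{GW3} found infinitely many weak solutions, but their limits at infinity were not identified. Guillod-Korobkov-Ren \cite{GKR} solved \eqref{NS} when $\cF=0$ and $u_\infty=0$, and when $|u_\infty|$ is large compared with $F$. They posed the remaining cases as the key open problem. For $\cF\ne0$ and $u_\infty=0$, Guillod-Wittwer \cite{GW1} predicted the decay $|x|^{-1/3}$. Fujii proved ill-posedness in critical Besov spaces \cite{Fu1} and non-uniqueness for a force in $\dot H^{-2}$ \cite{Fu2}. None of these results gives an obstruction for $D$-solutions, which might decay arbitrarily slowly.

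Here we find such an obstruction. Near a radial flow with $|\mu|>4\sqrt3$, every $D$-solution satisfies
\[
\cF\approx 2\pi\mu\,u_\infty^\perp ,
\]
with a small relative error. Thus the Stokes paradox survives in the full nonlinear equations: an arbitrarily small net force leaves no solution near the radial flow that vanishes at infinity. In particular, the construction of \cite{MT} has no analogue for $\cF\neq0$ around such a flow, whatever decay is allowed. The same relation gives non-uniqueness for smooth radial forces. Our non-existence result is local. It does not exclude solutions far from the radial flow, so the global existence problem of \cite{GKR} remains open.

The results are stated in Section 2. Section 3 begins with an outline of the argument and then gives the proofs.

\section{Main result}

Let $B_r=\{|x|<r\}$, $S_r=\{|x|=r\}$, $A_r=\{r<|x|<2r\}$ and $\Omega_r=\{|x|>r\}$. We write
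\[
(a_1,a_2)^\perp=(-a_2,a_1),\qquad U(x)=\frac{x^\perp}{|x|^2}.
\]
An \emph{exterior solution} in $\Omega_R$ is a smooth solution $(u,p)$ of the equations \eqref{NS} with $F=0$ in $\Omega_R$, such that $\nabla u\in L^2(\Omega_R)$ and $\int_{S_r}u\cdot n\,ds=0$ for $r>R$. Its net force is
\begin{equation}\label{force}
\cF=\int_{S_r}\big((u\cdot n)u+pn-\partial_nu\big)\,ds,
\end{equation}
which does not depend on $r>R$. A $D$-solution of \eqref{NS} with $F\in C_c^\infty(B_R;\R^2)$ is an exterior solution in $\Omega_R$, and then $\cF=\int F\,dx$.

The condition $|\mu_*|>4\sqrt3$ is equivalent to $\Real\sqrt{1+i\mu_*}>2$. For such $\mu_*$ we fix $\sigma$ with
\[
2<\sigma<\min\big\{3,\ \Real\sqrt{1+i\mu_*}\big\}.
\]

\begin{thm}\label{thm:1}
Let $|\mu_*|>4\sqrt3$, $M>0$ and $0<\kappa\le1$. There is $\eps=\eps(\mu_*,\sigma,M,\kappa)>0$ with the following property. Let $R>0$, and let $u$ be an exterior solution in $\Omega_R$ such that
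\begin{equation}\label{close}
\|u-\mu_*U\|_{L^2(A_R)}\le\eps,\qquad R^2\int_{\Omega_R}|\nabla u|^2dx\le M .
\end{equation}
Then
\begin{equation}\label{lift}
|\cF-2\pi\mu_*u_\infty^\perp|\le\kappa|u_\infty| .
\end{equation}
In particular, $u_\infty=0$ if and only if $\cF=0$. In that case there is $\mu\in\R$ such that
\begin{equation}\label{decay}
u(x)=\mu U(x)+O(|x|^{1-\sigma})\qquad\text{as }|x|\to\infty,
\end{equation}
and $4\pi\mu=\int x^\perp\cdot F\,dx$ if $u$ is a $D$-solution of \eqref{NS}.
\end{thm}

As in \cite{MT}, a radial function $\phi_*\in C_c^\infty(B_R)$ defines a force and a radial solution of \eqref{NS} by
\begin{equation}\label{radial}
F_*=(\partial_2\phi_*,-\partial_1\phi_*),\qquad u_*(x)=U(x)\int_0^{|x|}s\phi_*(s)\,ds .
\end{equation}
In $\Omega_R$ we have $u_*=\mu_*U$, where $\mu_*=\int_0^Rs\phi_*(s)\,ds$.

\begin{cor}\label{cor:1}
Let $u_*$ be given by \eqref{radial} with $|\mu_*|>4\sqrt3$. There is $\eps_*>0$ such that, for every $F\in C_c^\infty(B_R;\R^2)$ with $\int F\,dx\neq0$, the system \eqref{NS} has no $D$-solution satisfying
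\[
\lim_{|x|\to\infty}u(x)=0,\qquad \|\nabla(u-u_*)\|_{L^2(\R^2)}\le\eps_* .
\]
\end{cor}

When the net force vanishes, it is uniqueness that fails.

\begin{thm}\label{thm:2}
$(1)$ Let $F_*$ be given by \eqref{radial} with $|\mu_*|>4\sqrt3$. For every sufficiently small $d>0$, the system \eqref{NS} with $F=F_*$ has a $D$-solution such that
\[
\|u-u_*\|_{L^2(A_R)}=d,\qquad u(x)=\mu_*U(x)+O(|x|^{1-\sigma}).
\]

$(2)$ For every $F\in C_c^\infty(B_R;\R^2)$ with $\int F\,dx=0$, the system \eqref{NS} has a $D$-solution with $u_\infty=0$ such that
\[
\inf_{r\ge R}\ \sup_{r<|x|<4r}|x|\,|u(x)-\mu U(x)|>0\qquad\text{whenever }|\mu|>4\sqrt3 .
\]
\end{thm}

The solutions in (1) are not radial, since $u_*$ is the only radial solution that vanishes at infinity. Solutions with different $d$ are not rotations of one another. For the same force, (2) gives a further solution whose far field differs from that of $u_*$.

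The number $4\sqrt3$ is the threshold of \cite{HW}. The assertion \eqref{decay} fails at this value, where the spiral solutions of Guillod-Wittwer \cite{GW2} bifurcate from $\mu_*U$. They are of order $|x|^{-1}$ but are not asymptotic to a radial flow.

For the potential flow $V+\mu_*U$, the relation \eqref{lift} is the classical Kutta-Joukowski formula. The difficulty is that \eqref{close} allows a general $D$-solution to change its behavior far away. The known estimates for $u_\infty$ in \cite{GKR,KR,KZ} prevent such a change when the exterior $L^2$ norm of $\nabla u$, or of the vorticity, is small compared with the mean velocity. Here the relevant mean velocity has size $|\cF|$ and can be arbitrarily small. Proposition \ref{prop:4} shows that smallness of the vorticity on a single circle suffices, provided its $L^2$ norm obeys a polynomial bound.

\section{Proof}

\subsection{Outline}

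We follow the solution outward. As long as it stays close to $\mu_*U$, its vorticity decays like $|x|^{-\sigma}$. Hence it can leave $\mu_*U$ only by acquiring a uniform stream $V$, and then $\cF\approx2\pi\mu_*V^\perp$. At that radius the vorticity is very small in the units set by $V$. We show that it then decays at the sharp rate of a wake, which is enough to give $u_\infty\approx V$.

Let $u$ be an exterior solution. Since its flux is zero, there is a stream function $\psi$ with $\nabla\psi=u^\perp$. Put
\[
\omega=\partial_1u_2-\partial_2u_1,\qquad \Phi=p+\tfrac12|u|^2,\qquad \cL=\Delta-u\cdot\nabla .
\]
Then
\begin{equation}\label{id}
\nabla\Phi=(\nabla\omega)^\perp-\omega\nabla\psi,\qquad \cL\omega=0,\qquad \cL\Phi=\omega^2,\qquad \cL\psi=-\omega .
\end{equation}
We write $\bar u(r)$ for the mean of $u$ over $S_r$, and $W(r)=\sup_{|x|\ge r}|\omega|$. The hypothesis \eqref{close} and the conclusions of Theorem \ref{thm:1} are invariant under rotations and under the scaling $u\mapsto\lambda u(\lambda\,\cdot)$.

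We use the following known facts. The last one is needed only for Theorem \ref{thm:2}.

\begin{itemize}
\item[(K1)] For an exterior solution, $u\to u_\infty$ and $\omega\to0$ uniformly at infinity \cite{GiW,KPR}.
\item[(K2)] If two unforced solutions are bounded in $H^1$ or in $L^\infty$ on an annulus, then all their derivatives are bounded on compact subsets. On such subsets, their difference in $C^2$ and the difference of their pressure gradients in $C^0$ are at most a constant times their difference in $L^2$ on the annulus. This follows from the interior Stokes estimates \cite[Chapter IV]{Ga}.
\item[(K3)] For an unforced solution in $\{r_1\le|x|\le r_2\}$,
\[
|\bar u(r_1)-\bar u(r_2)|\le C\|\nabla u\|_{L^2(r_1<|x|<r_2)}+2/r_1
\]
with an absolute constant $C$. Indeed, \cite[Section 3]{GKR} bounds the left side by $C(1+\frac1{r_1m})\|\nabla u\|_{L^2}$, where $m=\max_i|\bar u(r_i)|$, and the case $m<1/r_1$ is trivial.
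\item[(K4)] A $D$-solution of \eqref{NS} with $u_\infty\ne0$ satisfies $\int|\nabla u|^2dx=\int F\cdot(u-u_\infty)\,dx$. This follows from the asymptotics in \cite{Sa,Sm}.
\item[(K5)] Let $S^1$ act orthogonally and strongly continuously on a Hilbert space $H$, with fixed subspace $H_0$. Let $O$ be a bounded invariant open set, and let $T:\overline O\to H$ be compact and equivariant, with no fixed point on $\partial O$. Then $\deg(I-T,O,0)=\deg((I-T)|_{H_0},O\cap H_0,0)$; see \cite{IV,Ra}.
\end{itemize}

\subsection{Basic formulas}

The first proposition rests on an observation of Amick \cite{Am} about level curves of the vorticity.

\begin{prop}\label{prop:1}
Let $u$ be an exterior solution in $\Omega_R$, and let $Q\supset\overline{B_R}$ be a Jordan domain. Then
\[
\sup_{\R^2\setminus Q}|\omega|\le\osc_{\partial Q}\omega .
\]
\end{prop}

{\it Proof of Proposition \ref{prop:1}.}
By (K1) and the maximum principle, the left side equals $\max_{\partial Q}|\omega|$. So it suffices to show that $\omega$ has a zero on $\partial Q$. Suppose, say, that $\omega>0$ there, and choose a regular value $s\in(0,\min_{\partial Q}\omega)$. The set $\{\omega=s\}\setminus Q$ is nonempty, compact and disjoint from $\partial Q$, so it contains a smooth closed curve. On this curve, $\nabla(\Phi+s\psi)=(\nabla\omega)^\perp$ is a nowhere vanishing tangent field. This is impossible. \qed

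\medskip

We identify $x$ with $z=x_1+ix_2$ and put $q=u_1-iu_2$. Then $\partial_{\bar z}q=-i\omega/2$, and $\mu U$ corresponds to $-i\mu/z$. For $R<a\le r\le r'$, Green's formula gives
\begin{equation}\label{mean}
\bar q(r)-\bar q(r')=\frac i{2\pi}\int_{r<|\xi|<r'}\frac{\omega(\xi)}{\xi}\,dA(\xi),
\end{equation}
where the bar denotes the circular mean. Apply the Cauchy-Pompeiu formula in $\{a<|\xi|<r'\}$, subtract \eqref{mean}, and let $r'\to\infty$. Since $q$ is bounded, we obtain, for $|z|>a$,
\begin{equation}\label{rep}
q(z)=\bar q(r)+h_a(z)+\frac i{2\pi}\int_{|\xi|>a}\omega(\xi)\Big(\frac1{\xi-z}-\frac{1_{|\xi|>r}}{\xi}\Big)dA(\xi),
\qquad h_a(z)=\frac1{2\pi i}\oint_{S_a}\frac{q(\xi)\,d\xi}{z-\xi}.
\end{equation}
We will estimate the distant part of this integral as follows. If $|\omega|\le b/r$ in $\Omega_r$ and $\int_{\Omega_r}\omega^2dx\le D$, then
\begin{equation}\label{tail}
r\int_{\Omega_r}\frac{|\omega(\xi)|}{|\xi|^2}\,dA(\xi)\le Cb\log\Big(2+\frac{\sqrt D}{b}\Big).
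\end{equation}
To see this, use the pointwise bound for $|\xi|<r(2+\sqrt D/b)$ and the Cauchy-Schwarz inequality elsewhere.

\subsection{Vorticity near the radial flow}

The next proposition expresses the mechanism of \cite{HW} in a form that applies to any exterior solution.

\begin{prop}\label{prop:2}
There are $L\ge2$ and $\delta\in(0,1)$, depending only on $\mu_*$ and $\sigma$, with the following property. If $u$ is an exterior solution in $\Omega_R$, $r>R$, and $|x||u-\mu_*U|\le\delta$ for $r\le|x|\le L^2r$, then
\[
W(Lr)\le L^{-\sigma}W(r).
\]
\end{prop}

{\it Proof of Proposition \ref{prop:2}.}
Suppose first that $\Delta\theta=\mu_*U\cdot\nabla\theta$ and $|\theta|\le1$ in $\{1<|x|<L^2\}$. For $n\ne0$, the Fourier mode $\theta_n(r)$ is a combination of $r^{\pm\zeta_n}$, where $\zeta_n=\sqrt{n^2+in\mu_*}$ and $\Real\zeta_n\ge\max\{|n|,\Real\zeta_1\}$. Therefore
\[
|\theta_n(L)|=\Big|\frac{\theta_n(1)+\theta_n(L^2)}{L^{\zeta_n}+L^{-\zeta_n}}\Big|\le4L^{-\Real\zeta_n},
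\qquad
\osc_{S_L}\theta\le C(\mu_*)L^{-\Real\zeta_1}.
\]
Fix $L$ so that $C(\mu_*)L^{-\Real\zeta_1}<L^{-\sigma}$.

If no $\delta$ works, then after scaling there are exterior solutions $u_k$ with $u_k\to\mu_*U$ uniformly on $\{1\le|x|\le L^2\}$ and $W_k(L)>L^{-\sigma}W_k(1)$. By the interior $W^{2,4}$ estimate, a subsequence of $\omega_k/W_k(1)$ converges locally uniformly to a function $\theta$ as above. Proposition \ref{prop:1} gives $\osc_{S_L}\theta\ge L^{-\sigma}$, a contradiction. \qed

\subsection{Vorticity in a nearly uniform flow}

The wake of a nearly uniform flow may bend, so we measure its width with the stream function. Let $\Psi$ be a smooth function on $\R^2$ with $\Psi(0)=0$, and put
\[
Q_t=\{x\in B_{2t^2}:\ |x_1|<t^2,\ |\Psi(x)|<t\}.
\]
If $t\ge10$ and $|\nabla\Psi-e_2|\le1/10$ in $B_{2t^2}$, then $Q_t$ is a curvilinear rectangle which contains $B_{t/2}$ and has area at most $5t^3$. For an exterior solution in $\Omega_R$ with $R<t/2$, we define
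\[
w(t)=\sup_{\R^2\setminus Q_t}|\omega|,\qquad J(t)=\int_{\partial Q_t}(\Phi u-\nabla\Phi)\cdot n\,ds .
\]
The energy flux $J$ does not change when a constant is added to $\Phi$. By \eqref{id},
\begin{equation}\label{flux}
J(t')=J(t)-\int_{Q_{t'}\setminus Q_t}\omega^2dx\qquad(t<t').
\end{equation}

\begin{prop}\label{prop:3}
There are absolute constants $\Lambda\ge10$, $C_0>0$ and $0<\delta_1<1/(2\Lambda^2)$ with the following property. Let $t\ge1/\delta_1$, and let $u$ be an exterior solution in $\Omega_R$ with $R<t/2$. Suppose that $\Psi=\psi$ for $|x|\ge t/2$, and that
\[
|\nabla\Psi-e_2|\le\delta_1\ \text{ in }B_{t^2/\delta_1},\qquad t\,w(t)\le\delta_1 .
\]
Then
\begin{equation}\label{step}
w(\Lambda t)\le\Lambda^{-5/2}w(t)+C_0\,t^{-2}|J(t)| .
\end{equation}
\end{prop}

{\it Proof of Proposition \ref{prop:3}.}
Let $G=\R^2\setminus[-1,1]^2$, with coordinates $(X,Y)$, and let $\Gamma_\Lambda$ be the boundary of $\{|X|<\Lambda^2,\ |Y|<\Lambda\}$. Fix $\chi_0\in C_c^\infty((-3,3)^2)$ equal to $1$ on $[-2,2]^2$.

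{\it Step 1: The limit problem.}
Let $\theta$ and $\varphi$ be distributions on $G$ satisfying
\begin{equation}\label{limit}
\varphi_Y=-\theta,\qquad\varphi_X=-\theta_Y,\qquad|\theta|\le1 .
\end{equation}
Both solve the heat equation with time variable $X$, and so they are smooth. Put
\[
j=-\int\varphi\,(\partial_X+\partial_Y^2)\chi_0\,dXdY .
\]
We claim that, with an absolute constant $C_0$,
\begin{equation}\label{model}
\osc_{\Gamma_\Lambda}\theta\le C_0\big(|j|+\Lambda^{-3}\big)\qquad(\Lambda\ge10).
\end{equation}

For $X<-1$, the function $\theta$ is a bounded ancient solution, hence a constant $c$. Thus $\tilde\varphi=\varphi+cY-c'$ vanishes there for some constant $c'$. By \eqref{limit} and the interior estimate for $\theta_Y$, the gradient of $\tilde\varphi$ is bounded by an absolute constant outside $[-\frac32,\frac32]^2$. Hence $(1-\chi_0)\tilde\varphi$ grows at most linearly and vanishes for $X<-1$. It solves the heat equation with a source $S$ which is supported in $[-3,3]^2$ and bounded by an absolute constant. Integration by parts gives $\int S=j$.

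By uniqueness, $(1-\chi_0)\tilde\varphi=E*S$, where $E$ is the heat kernel. So $\theta-c=-\partial_YE*S$ on $\Gamma_\Lambda$. Within distance $5$ of $\Gamma_\Lambda$ we have $|\partial_YE|\le C\Lambda^{-2}$ and $|\nabla\partial_YE|\le C\Lambda^{-3}$. This proves \eqref{model}. We fix $\Lambda$ so that $C_0\Lambda^{-3}<\Lambda^{-5/2}$.

{\it Step 2: Compactness.}
Suppose that \eqref{step} fails along a sequence of solutions that satisfy the hypotheses with $\delta_1=\delta_k\to0$. We omit the index $k$ from $u$, $t$ and $w=w(t)>0$. Use the coordinates
\[
X=x_1/t^2,\qquad Y=\Psi(x)/t .
\]
Their range exhausts $\R^2$, and $Q_t$ corresponds to $(-1,1)^2$. On compact subsets of $G$ we have $u\to e_1$ uniformly, and
\[
dx=\frac{t^3}{u_1}\,dXdY,\qquad\partial_X=\frac{t^2}{u_1}\,u\cdot\nabla,\qquad\partial_Y=\frac t{u_1}\,\partial_2 .
\]
Since $\Delta\psi=-\omega$ and $tw\to0$, every smooth $\chi(X,Y)$ satisfies
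\begin{equation}\label{test}
t^2\,u\cdot\nabla\chi\to\chi_X,\qquad t^2\Delta\chi\to\chi_{YY}\qquad\text{locally uniformly in }G .
\end{equation}

Put $\theta_k=\omega/w$, $\varphi_k=\Phi/(tw)$ and $g=t\nabla\omega/w$, where the pressure is normalized by $\varphi_k(2,0)=0$. For $\chi\in C_c^\infty(G)$,
\[
2\int\chi^2|\nabla\omega|^2dx=\int\omega^2(\Delta+u\cdot\nabla)(\chi^2)\,dx\le Ctw^2 .
\]
Thus $g$ is bounded in $L^2_{loc}(G)$. The interior gradient estimate for $\cL\omega=0$ on unit disks also gives $|\nabla\omega|\le Cw$ on compact subsets of $G$. By \eqref{id},
\[
\partial_Y\varphi_k=-\theta_k+\frac{g_1}{tu_1},\qquad
\partial_X\varphi_k=-g_2+\frac{u_2}{u_1}g_1,\qquad
\partial_Y\theta_k=\frac{g_2}{u_1}.
\]
So $\partial_Y\varphi_k$ is bounded in $L^\infty_{loc}$, and $\partial_X\varphi_k$ in $L^2_{loc}$. Averaging in $Y$ over an interval of length $h$, we find locally that
\[
|\varphi_k(X,Y)-\varphi_k(X',Y)|\le Ch+C(|X-X'|/h)^{1/2}.
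\]
Hence, along a subsequence, $\varphi_k\to\varphi$ locally uniformly and $\theta_k\to\theta$ weakly-$*$, and the limits satisfy \eqref{limit}.

Finally, \eqref{id} and integration by parts give
\[
J(t)=-\int\Phi\,(u\cdot\nabla+\Delta)\chi_0\,dx+\int_{\R^2\setminus Q_t}\chi_0\,\omega^2dx .
\]
The last term is $O(t^3w^2)$. By \eqref{test}, it follows that $J(t)/(t^2w)\to j$.

{\it Step 3: Uniform convergence of $\theta_k$.}
We use Bernstein's method. Let $z_k\to z_0\in G$, and fix a small $h>0$. Let $P$ be the box of half-lengths $h^2$ in $X$ and $h$ in $Y$ centered at $z_k$. Put $s=ht$, so that $s|\omega|\le1/4$ in $P$ for large $k$. Let $c=w\theta(z_0)$ and
\[
a=\omega-c,\qquad b=\Phi+c\psi-c',\qquad\beta=\sup_P|b| ,
\]
where the constant $c'$ is chosen so that $b(z_k)=0$. By \eqref{id},
\[
\cL a=0,\qquad\cL b=\omega a,\qquad |a||u|\le|\nabla a|+|\nabla b| .
\]
Choose a cut-off function $\chi$ supported in $P$ with $\chi(z_k)=1$, $|\nabla\chi|\le C/s$ and $|\cL(\chi^2)|\le C/s^2$. In $P$ we have, with an absolute constant $C_1$,
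\begin{gather*}
\cL(s^2\chi^2a^2)\ge-C_1a^2,\qquad \cL\big((\psi-\psi(z_k))^2\big)\ge1,\\
\cL(a^2+b^2)\ge a^2|u|^2-2|ab\,\omega|\ge\tfrac12a^2-4\beta^2/s^2 .
\end{gather*}
Therefore
\[
s^2\chi^2a^2+2C_1(a^2+b^2)+8C_1\beta^2s^{-2}(\psi-\psi(z_k))^2
\]
is a subsolution of $\cL$ in $P$. The maximum principle yields $|a(z_k)|\le C(w+\beta)/s$, and so
\[
|\theta_k(z_k)-\theta(z_0)|\le\frac C{ht}+\frac Ch\,\osc_P\big(\varphi_k+\theta(z_0)Y\big).
\]
Since $\varphi$ is smooth and $\varphi_Y(z_0)=-\theta(z_0)$, the upper limit of the right side is $O(h)$. Letting $h\to0$, we conclude that $\theta_k\to\theta$ locally uniformly.

Now Proposition \ref{prop:1} and \eqref{model} give
\[
\limsup_{k\to\infty}\frac{w(\Lambda t)}{w(t)}\le\osc_{\Gamma_\Lambda}\theta<C_0|j|+\Lambda^{-5/2}.
\]
As $J(t)/(t^2w)\to j$, this contradicts the failure of \eqref{step}. \qed

\subsection{The velocity at infinity}

\begin{prop}\label{prop:4}
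For $K,N\ge1$ there is $\eta_0>0$ with the following property. Let $u$ be an exterior solution in $\Omega_R$, let $R<a\le1$ and $0<\eta\le\eta_0$, and suppose that
\[
|\bar u(a)|=1,\qquad a\max_{S_a}|u|\le K,\qquad\max_{S_a}|\omega|\le\eta,\qquad\int_{\Omega_a}\omega^2dx\le\eta^{-N}.
\]
Then $|u_\infty-\bar u(a)|\le\eta^{1/2}$.
\end{prop}

{\it Proof of Proposition \ref{prop:4}.}
We may assume $\bar u(a)=e_1$. The constants below depend only on $K$ and $N$. By the maximum principle, $|\omega|\le\eta$ in $\Omega_a$.

Let $r_0\ge2$, and normalize $\psi$ so that $\psi=x_2$ at some point of $S_{r_0}$. Put
\[
\Psi=x_2+\chi_1(x/r_0)(\psi-x_2),
\]
where $\chi_1$ is a fixed smooth function equal to $0$ on $B_1$ and to $1$ outside $B_2$. There is an absolute constant $\delta_2\in(0,1)$ such that, for $\varrho\ge2r_0$, the bound $|u-e_1|\le\delta_2$ on $\{r_0\le|x|\le\varrho\}$ implies $|\nabla\Psi-e_2|\le\delta_1$ in $B_\varrho$. We take
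\[
r_0=4K/\delta_2,\qquad t_0=\max\{4r_0,1/\delta_1\},\qquad t_j=\Lambda^jt_0,\qquad\varrho_j=t_j^2/\delta_1,
\]
and we require $\eta_0^{1/2}\le\delta_2/2$. With a constant $A\ge t_0^2$ chosen below, we prove by induction that
\begin{gather}
w(t_j)\le A\eta\,t_j^{-2},\label{ind1}\\
|u(x)-e_1|\le2K/|x|+\eta^{1/2}\qquad(2\le|x|\le\varrho_j).\label{ind2}
\end{gather}
Note that \eqref{ind2} gives $|\nabla\Psi-e_2|\le\delta_1$ in $B_{\varrho_j}$, and that $\varrho_j\ge2t_{j+1}^2$. For $j=0$, we read \eqref{ind1} as the bound $|\omega|\le A\eta t_0^{-2}$ in $\Omega_a$, which holds.

{\it Step 1: The velocity.}
Assume \eqref{ind1} for all indices up to $j$, and \eqref{ind2} for all indices less than $j$. Then $|Q_{t_i}|\le5t_i^3$ for $1\le i\le j$, and
\[
|\omega|\le A\eta\Big(t_j^{-2}+\sum_{i=1}^jt_{i-1}^{-2}1_{Q_{t_i}}\Big)\qquad\text{in }\Omega_a .
\]
We apply \eqref{rep} with $r=a$ and $2\le|z|\le\varrho_j$. First, $|h_a(z)|\le2K/|z|$. Next, $\int_E|\xi-z'|^{-1}dA(\xi)\le2(\pi|E|)^{1/2}$ for every measurable set $E$ and every point $z'$. So the part $|\xi|<2\varrho_j$ of the integral in \eqref{rep} is at most
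\[
CA\eta\Big(\varrho_jt_j^{-2}+\sum_{i=1}^jt_{i-1}^{-2}t_i^{3/2}\Big)\le CA\eta .
\]
By \eqref{tail} with $b=2A\eta/\delta_1$, the remaining part is at most $CA\eta\log(1/\eta)$. These bounds are uniform in $j$. Hence \eqref{ind2} holds for $j$ if $\eta_0$ is small, depending on $A$.

{\it Step 2: The vorticity.}
By \eqref{ind2} for $j=0$, the interior gradient estimate and \eqref{id}, we have $|\nabla\Phi|\le C\eta$ on $\partial Q_{t_0}$. Subtracting a constant from $\Phi$, we obtain $|J(t_0)|\le C_2\eta$, with $C_2$ independent of $A$. Then \eqref{flux} gives
\[
|J(t_j)|\le C_2\eta+5A^2\eta^2\sum_{i=1}^jt_i^3t_{i-1}^{-4}\le2C_2\eta
\]
for small $\eta_0$. Also $t_jw(t_j)\le A\eta\le\delta_1$. Thus Proposition \ref{prop:3} applies, and
\[
w(t_{j+1})\le\big(\Lambda^{-1/2}A+2C_0C_2\Lambda^2\big)\eta\,t_{j+1}^{-2}.
\]
With $A=\max\{t_0^2,4C_0C_2\Lambda^2\}$, this is \eqref{ind1} for $j+1$.

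The induction is complete, and we let $|x|\to\infty$ in \eqref{ind2}. \qed

\subsection{Proof of Theorem \ref{thm:1} and Corollary \ref{cor:1}}

By scaling we take $R=3/4$. Constants may depend on $\mu_*$, $\sigma$ and $M$. By \eqref{close} and (K2),
\[
|u-\mu_*U|+|\omega|\le C\eps\qquad(1\le|x|\le5/4),
\]
and hence $W(1)\le C\eps$. With $\delta$ from Proposition \ref{prop:2}, define
\[
\rho=\sup\{r>1:\ |x||u-\mu_*U|\le\delta\ \text{ for }1\le|x|\le r\}\in[5/4,\infty].
\]

{\it Step 1: Estimates up to the radius $\rho$.}
Iterating Proposition \ref{prop:2} and using the monotonicity of $W$, we obtain
\begin{equation}\label{W}
W(r)\le C\eps\min\{r,\rho\}^{-\sigma}\qquad(r\ge1).
\end{equation}
By \eqref{mean},
\begin{equation}\label{mean2}
|\bar u(r)-\bar u(r')|\le C\eps r^{1-\sigma}\qquad(1\le r\le r'\le\rho).
\end{equation}

Now use \eqref{rep} with $a=1$ and $5/4\le|z|=r\le\rho$. We have $|h_1(z)+i\mu_*/z|\le C\eps/r$. Since $\sigma>2$, the part $|\xi|<2r$ of the integral is at most $C\eps/r$. By \eqref{tail} with $b=C\eps r^{1-\sigma}$, the rest is at most
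\[
Cb\log(2+C/b)\le Cb^{1/(\sigma-1)}\le C\eps^{1/2}/r ,
\]
where we used $2<\sigma<3$. Consequently,
\begin{equation}\label{near}
|u(x)-\mu_*U(x)-\bar u(|x|)|\le C\eps^{1/2}/|x|\qquad(5/4\le|x|\le\rho).
\end{equation}

{\it Step 2: The case $\rho=\infty$.}
Here $u_\infty=0$ and $|\omega|\le C|x|^{-\sigma}$. Letting $r\to\infty$ in \eqref{rep}, we get
\[
q(z)=h_1(z)+\frac i{2\pi}\int_{|\xi|>1}\frac{\omega(\xi)}{\xi-z}\,dA(\xi)=-\frac{i\mu}z+O(|z|^{1-\sigma}).
\]
The number $\mu$ is real because the flux is zero. This is \eqref{decay}.

By (K2) on dyadic annuli, $\nabla(u-\mu U)=O(|x|^{-\sigma})$ and $\nabla p=O(|x|^{-3})$. Letting $r\to\infty$ in \eqref{force}, we find $\cF=0$, so \eqref{lift} holds. If $u$ solves \eqref{NS}, we multiply the equation by $x^\perp$ and by $u$, integrate over $B_r$, and let $r\to\infty$. This gives $4\pi\mu=\int x^\perp\cdot F\,dx$ and the energy equality
\begin{equation}\label{energy}
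\int_{\R^2}|\nabla u|^2dx=\int_{\R^2}F\cdot u\,dx .
\end{equation}

{\it Step 3: The case $\rho<\infty$.}
Put $V=\bar u(\rho)$. We have $\max_{S_\rho}|x||u-\mu_*U|=\delta$, and $U$ has mean zero. So \eqref{near} gives, for small $\eps$,
\[
\delta/2\le\rho|V|\le\delta .
\]
On the other hand, $|V|\le C\eps$ by \eqref{mean2}. Hence $\rho\ge1/(C\eps)$.

By \eqref{mean2} and \eqref{near}, we have $|u-\mu_*U-V|\le C\eps^{1/2}/\rho$ for $\rho/2\le|x|\le\rho$. The field $\mu_*U+V$ is an exact solution, with pressure $-\frac12|\mu_*U+V|^2$. Its net force is
\[
\frac{\mu_*}r\int_{S_r}\big((V\cdot n)n^\perp-(V\cdot n^\perp)n\big)ds=2\pi\mu_*V^\perp .
\]
Comparing the two solutions on $S_{3\rho/4}$ by the rescaled form of (K2), we obtain
\begin{equation}\label{FV}
|\cF-2\pi\mu_*V^\perp|\le C\eps^{1/2}/\rho\le C\eps^{1/2}|V| .
\end{equation}

Now consider $\hat u(x)=|V|^{-1}u(x/|V|)$, and put $a=\rho|V|\le1$ and $\eta=\rho^{2-\sigma}$. The mean of $\hat u$ over $S_a$ is $V/|V|$, and $a|\hat u|\le|\mu_*|+1$ on $S_a$. By \eqref{W} and \eqref{close}, for small $\eps$,
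\[
\max_{S_a}|\hat\omega|\le C\eps\rho^{2-\sigma}\le\eta,\qquad
\int_{\Omega_a}\hat\omega^2dx\le C\rho^2\le\eta^{-3/(\sigma-2)} .
\]
Since $\eta\le(C\eps)^{\sigma-2}$, Proposition \ref{prop:4} applies and yields
\[
|u_\infty-V|\le\eta^{1/2}|V| .
\]
Thus $u_\infty\ne0$. Together with \eqref{FV}, this gives \eqref{lift} for small $\eps$. Since $2\pi|\mu_*|>\kappa$, we also have $\cF\ne0$. This proves Theorem \ref{thm:1}. \qed

\medskip

{\it Proof of Corollary \ref{cor:1}.}
Suppose that such a solution exists, and let $r=1/\eps_*>2R$. By (K3) with $r_2\to\infty$,
\[
|\bar u(r)|\le C\|\nabla u\|_{L^2(\Omega_r)}+2/r\le C\eps_* .
\]
The circular means of $u_*$ vanish. So the Cauchy-Schwarz inequality gives
\[
|\bar u(s)-\bar u(r)|\le\eps_*\big(\log(r/R)\big)^{1/2}\qquad(R\le s\le2R).
\]
By the Poincar\'e inequality, $\|u-u_*\|_{L^2(A_R)}\to0$ as $\eps_*\to0$, uniformly in $F$ and $u$. For small $\eps_*$, Theorem \ref{thm:1} gives $\cF=0$, a contradiction. \qed

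\subsection{Proof of Theorem \ref{thm:2}}

Throughout, $\int F\,dx=0$. By the Poincar\'e inequality, $|\int F\cdot v\,dx|\le C_F\|\nabla v\|_{L^2(B_R)}$.

{\it Step 1: Solutions in large disks.}
This step follows \cite{Le,GKR}. Let $\varrho>2R$ and $V\in\R^2$, and let $H$ be the space of solenoidal fields in $H^1_0(B_\varrho)$. For $v\in H$, let $T_V(v)\in H$ solve the Stokes system with force $F-(V+v)\cdot\nabla v$. The map $(V,v)\mapsto T_V(v)$ is compact. Its fixed points give the solutions $u=V+v$ in $B_\varrho$ with boundary value $V$.

Testing with $v$ shows that $\|\nabla v\|_{L^2}\le C_F$ whenever $v=\tau T_V(v)$ with $0\le\tau\le1$. So a fixed point exists. Each fixed point satisfies
\begin{equation}\label{disk}
\int_{B_\varrho}|\nabla u|^2dx=\int F\cdot u\,dx\le C_F^2,\qquad|\bar u(r)-V|\le C\quad(R\le r\le\varrho).
\end{equation}
The last bound is (K3), and $C$ does not depend on $\varrho$ or $V$.

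Let $u_j$ be such solutions with $\varrho_j\to\infty$ and $V_j\to V$. By \eqref{disk} and interior regularity, a subsequence converges in $C^\infty_{loc}$ to a $D$-solution $u$ with
\begin{equation}\label{ineq}
\int_{\R^2}|\nabla u|^2dx\le\int F\cdot u\,dx\le C_F^2 .
\end{equation}
We call $u$ a \emph{Leray solution for $V$}.

If a Leray solution for $V$ satisfies \eqref{energy}, then $u_\infty=V$. Indeed, in that case $\|\nabla u_j\|_{L^2(B_{\varrho_j}\setminus B_r)}\to\|\nabla u\|_{L^2(\Omega_r)}$. Then (K3) gives
\[
|\bar u(r)-V|\le C\|\nabla u\|_{L^2(\Omega_r)}+2/r,
\]
and we let $r\to\infty$.

{\it Step 2: Proof of $(1)$.}
Let $\eps$ be given by Theorem \ref{thm:1} for $M=R^2C_F^2$ and $\kappa=1$, and let $0<d\le\eps$. For $s\ge0$, put
\[
O_s=\{v\in H:\ \|\nabla v\|_{L^2}<C_F+1,\ \|se_1+v-u_*\|_{L^2(A_R)}<d\}.
\]
By \eqref{disk}, there is $s_1$, independent of $\varrho$, such that $T_{s_1e_1}$ has no fixed point in $\overline{O_{s_1}}$.

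We claim that, for large $\varrho$, the map $T_{se_1}$ has a fixed point on $\partial O_s$ for some $s\in[0,s_1]$. Otherwise, homotopy invariance gives $\deg(I-T_0,O_0,0)=0$. However, $T_0$ commutes with rotations and $O_0$ is invariant. The invariant fields in $H$ have the form $f(|x|)x^\perp$, and for them $v\cdot\nabla v$ is a gradient. On this subspace, $T_0$ is therefore the constant map with value $u_*-\mu_*x^\perp/\varrho^2$. This value lies in $O_0$ for large $\varrho$. By (K5) the degree is $1$, which proves the claim.

By \eqref{disk}, the fixed point just found satisfies $\|se_1+v-u_*\|_{L^2(A_R)}=d$. Letting $\varrho\to\infty$, we obtain a $D$-solution $u$ with $\|u-u_*\|_{L^2(A_R)}=d$ that satisfies \eqref{ineq}. Since $\cF=0$, Theorem \ref{thm:1} gives $u_\infty=0$ and \eqref{decay}. The coefficient $\mu$ is determined by $F_*$, so it is the same as for $u_*$. This proves (1).

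{\it Step 3: Proof of $(2)$.}
Let $|\mu|>4\sqrt3$. We claim that there is $\eps'(\mu)>0$ such that every Leray solution $u$ for a nonzero $V$ satisfies
\begin{equation}\label{far}
\sup_{r<|x|<4r}|x||u-\mu U|\ge\eps'(\mu)\qquad(r\ge R).
\end{equation}
Suppose that this supremum is less than $\eps'\le1$ for some $r$, and put $r'=3r/2$. Subtract the energy identity in $B_{r'}$ from \eqref{ineq}. With (K2), we obtain
\[
\int_{\Omega_{r'}}|\nabla u|^2dx\le\Big|\int_{S_{r'}}(u\cdot\partial_nu-\Phi\,u\cdot n)\,ds\Big|\le\frac{M(\mu)}{r'^2}.
\]
Moreover, $\|u-\mu U\|_{L^2(A_{r'})}\le3\eps'$. If $\eps'$ is small, depending only on $\mu$, then Theorem \ref{thm:1} applies in $\Omega_{r'}$. Since $\cF=0$, we are in Step 2 of its proof, so $u_\infty=0$ and \eqref{energy} holds. But then Step 1 above gives $u_\infty=V\ne0$. This contradiction proves \eqref{far}.

Finally, take Leray solutions for a sequence $V_k\to0$ with $V_k\ne0$. By \eqref{disk}, a subsequence converges in $C^\infty_{loc}$. The limit $u$ satisfies \eqref{far} for every $|\mu|>4\sqrt3$, and by a diagonal argument it is a Leray solution for $V=0$. If $u_\infty\ne0$, then (K4) and $\cF=0$ give \eqref{energy}, and Step 1 gives $u_\infty=0$, a contradiction. Hence $u_\infty=0$, and (2) is proved. \qed

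\begin{thebibliography}{99}

\bibitem{Am} C. J. Amick, On Leray's problem of steady Navier-Stokes flow past a body in the plane, Acta Math. {\bf 161} (1988), 71--130.

\bibitem{FS} R. Finn and D. R. Smith, On the stationary solutions of the Navier-Stokes equations in two dimensions, Arch. Rational Mech. Anal. {\bf 25} (1967), 26--39.

\bibitem{Fu1} M. Fujii, Ill-posedness of the two-dimensional stationary Navier-Stokes equations on the whole plane, Ann. PDE {\bf 10} (2024).

\bibitem{Fu2} M. Fujii, Non-unique $L^2$ solutions to the stationary Navier-Stokes equations on the whole plane, arXiv:2608.17456.

\bibitem{Ga} G. P. Galdi, An Introduction to the Mathematical Theory of the Navier-Stokes Equations: Steady-State Problems, 2nd ed., Springer, 2011.

\bibitem{GHM} I. Gallagher, M. Higaki and Y. Maekawa, On stationary two-dimensional flows around a fast rotating disk, Math. Nachr. {\bf 292} (2019), 273--308.

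\bibitem{GiW} D. Gilbarg and H. F. Weinberger, Asymptotic properties of steady plane solutions of the Navier-Stokes equations with bounded Dirichlet integral, Ann. Scuola Norm. Sup. Pisa (4) {\bf 5} (1978), 381--404.

\bibitem{GKR} J. Guillod, M. Korobkov and X. Ren, Existence and uniqueness for plane stationary Navier-Stokes flows with compactly supported force, Comm. Math. Phys. {\bf 397} (2023), 729--762; arXiv:2111.11042.

\bibitem{GW1} J. Guillod and P. Wittwer, Asymptotic behaviour of solutions to the stationary Navier-Stokes equations in two-dimensional exterior domains with zero velocity at infinity, Math. Models Methods Appl. Sci. {\bf 25} (2015), 229--253.

\bibitem{GW2} J. Guillod and P. Wittwer, Generalized scale-invariant solutions to the two-dimensional stationary Navier-Stokes equations, SIAM J. Math. Anal. {\bf 47} (2015), 955--968.

\bibitem{GW3} J. Guillod and P. Wittwer, Existence and uniqueness of steady weak solutions to the Navier-Stokes equations in $\R^2$, Proc. Amer. Math. Soc. {\bf 146} (2018), 4429--4445.

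\bibitem{Hi} M. Higaki, Existence of planar non-symmetric stationary flows with large flux in an exterior disk, J. Differential Equations {\bf 360} (2023), 182--200.

\bibitem{HW} M. Hillairet and P. Wittwer, On the existence of solutions to the planar exterior Navier Stokes system, J. Differential Equations {\bf 255} (2013), 2996--3019.

\bibitem{IV} J. Ize and A. Vignoli, Equivariant Degree Theory, de Gruyter, 2003.

\bibitem{KPR} M. Korobkov, K. Pileckas and R. Russo, On convergence of arbitrary $D$-solution of steady Navier-Stokes system in 2D exterior domains, Arch. Ration. Mech. Anal. {\bf 233} (2019), 385--407.

\bibitem{KR} M. Korobkov and X. Ren, On basic velocity estimates for the plane steady-state Navier-Stokes system and its applications, arXiv:2405.17884.

\bibitem{KZ} M. Korobkov and Z. Zhuang, Sharp basic velocity estimates for the plane steady Navier-Stokes equations through vorticity, arXiv:2609.30844.

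\bibitem{Le} J. Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, J. Math. Pures Appl. {\bf 12} (1933), 1--82.

\bibitem{MT} Y. Maekawa and H. Tsurumi, Existence of the stationary Navier-Stokes flow in $\R^2$ around a radial flow, arXiv:2111.12432.

\bibitem{Ra} P. J. Rabier, Topological degree and the theorem of Borsuk for general covariant mappings with applications, Nonlinear Anal. {\bf 16} (1991), 399--420.

\bibitem{Sa} L. I. Sazonov, On the asymptotic behavior of the solution of the two-dimensional stationary problem of the flow past a body far from it, Math. Notes {\bf 65} (1999), 202--207.

\bibitem{Sm} D. R. Smith, Estimates at infinity for stationary solutions of the Navier-Stokes equations in two dimensions, Arch. Rational Mech. Anal. {\bf 20} (1965), 341--372.

\bibitem{Ya} M. Yamazaki, The stationary Navier-Stokes equation on the whole plane with external force with antisymmetry, Ann. Univ. Ferrara {\bf 55} (2009), 407--423.

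\end{thebibliography}

\end{document}
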